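\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\vt}{\vartheta}

\numberwithin{equation}{section}

\title[Uniform Boundedness in Kummer Towers]{Uniform Boundedness of Mordell--Weil Ranks in Kummer Towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

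\begin{abstract}
We prove that a non-isotrivial elliptic curve over $K(t)$, with $K$ a number field, acquires all of its points over $\bigcup_n \Kb(t^{1/n})$ at a level which depends only on $[K:\Q]$ and on the degrees of its Weierstrass coefficients. In particular, its rank in this tower is bounded in terms of these degrees alone. The proof is $p$-adic, and it needs no hypothesis on the reduction of the curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field of characteristic zero, and let $E$ be an elliptic curve over $K(t)$. \emph{All elliptic curves over $K(t)$ in this paper have non-constant $j$-invariant.} We say that $E$ has \emph{height at most $h$} if it has an equation
\[
y^2=x^3+A(t)x+B(t),\qquad A,B\in K[t],\quad \deg A\le 4h,\quad \deg B\le 6h.
\]
This restricts the degrees of $A$ and $B$, but not the size of their coefficients. We study the Mordell--Weil groups
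\[
\Gamma_n=E(\Kb(t^{1/n}))
\]
along the Kummer tower. Each $\Gamma_n$ is finitely generated, and Hodge theory bounds its rank by $10hn-2$.

One would like to know whether the rank stays bounded as $n$ grows and, if so, what the bound depends on. In positive characteristic the rank can be unbounded \cite{Ul02}, so reduction modulo a prime does not settle even the first question. Our main theorem answers both.

\begin{thm}[Main Theorem]\label{thm:main}
For all $h,D\ge1$ there is an integer $N=N(h,D)$ with the following property. If $K$ is a number field of degree at most $D$ and $E/K(t)$ has height at most $h$, then
\[
\bigcup_{n\ge1}E(\Kb(t^{1/n}))=E(\Kb(t^{1/N})).
\]
In particular, this group is finitely generated, of rank at most $10hN-2$. The same holds, with $N=N(h,K)$, when $K$ is a finite extension of $\Q_p$ and $p\ge5$.
\end{thm}

Every finitely generated field of characteristic zero embeds in a finite extension of $\Q_5$. So the theorem also gives finite generation in the Kummer tower for each individual curve over $\CC(t)$.

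The problem goes back to Shioda \cite{Shi} and Stiller \cite{Sti}, who found examples of bounded rank. Fastenberg \cite{Fas} proved boundedness under a numerical condition on the singular fibres. Berger \cite{Ber} and Ulmer \cite{Ul13} proved it for certain towers of surfaces dominated by products of curves. For equations with four monomials, Heijne \cite{Hei} obtained the uniform bound $68$. For general curves, Silverman \cite{Sil} bounded the rank over $K(t^{1/n})$ in terms of the number of divisors of $n$, assuming the Tate conjecture, and Ellenberg \cite{Ell} treated pro-$p$ towers under hypotheses on the image of Galois. We know of no earlier bound that is independent of both $n$ and the coefficients and applies to all curves of a given height.

\subsection{Relation to Noether--Lefschetz loci}
For fixed $n$, the curves of height at most $h$ which gain rank at level $n$ form a countable union of subvarieties of the space of pairs $(A,B)$. Infinitesimal Hodge theory controls the components of positive dimension in moduli, but it does not see isolated points; compare the discussion of the Zilber--Pink conjecture in \cite{BKU}. Theorem \ref{thm:main} says that, for large $n$, this locus contains no point at all of degree at most $D$.

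Maulik and Poonen \cite{MP} used $p$-adic power series to study such loci at a prime of good reduction. We cannot choose such a prime, because the singular fibres of $E$ may collide modulo any prescribed finite set of primes. Instead we fix one prime $p$ and allow every degeneration.

\subsection{The method}
We split $\Gamma_n$ into eigenspaces for the characters $t^\theta$, where $\theta\in\frac1n\Z$. If one faithful character occurs, then all of them do. We deduce that certain determinants vanish at many fractions $\theta=a/n$, and then show that these determinants vary too slowly with $\theta$ to do so. The passage from torsion characters to a continuous family is familiar from Bloch wave theory; see \cite[\S2.4]{AG} for an archimedean instance. Here the continuity is $p$-adic, as in Dwork's Boyarsky principle \cite{Dw83}.

Two observations make the argument uniform. First, sections over a $p$-adic disc have bounded rank modulo the formal group, however the singular fibres in the disc collide. Second, the contribution of these local sections can be treated as a finite list of free parameters. A Noetherian argument in the style of Bautin \cite{Bau} then gives estimates that do not deteriorate as the curve degenerates.

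\subsection{Questions}
The proof uses the compactness of the ring of integers of a local field, and it leaves two questions open.

\begin{quest}
Can $N$ be chosen to depend only on $h$, for all curves over $\CC(t)$?
\end{quest}

\begin{quest}
Is there an explicit upper bound for $N(h,D)$?
\end{quest}

\section{Setup and Preliminaries}

\subsection{The Picard--Fuchs operator}\label{sec:PF}
We may assume that the equation of $E$ is minimal at every finite place of $K(t)$. Put
\[
\Delta=4A^3+27B^2,\qquad J=4A^3/\Delta,\qquad \omega=dx/y,\qquad \vt=t\,d/dt .
\]
Let $\Sigma$ be the set of nonzero roots of $AB\Delta(2AB'-3A'B)$. It is nonempty and has at most $32h$ elements. Set
\[
R=\prod_{\xi\in\Sigma}(t-\xi)^2,\qquad m=\deg R\le64h .
\]
Classically, the periods of $\omega$ span the space of functions $\Delta^{-1/12}f(J)$, where $f$ solves the hypergeometric equation with parameters $(\frac1{12},\frac1{12};\frac23)$. Thus they are annihilated by
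\begin{equation}\label{eq:L}
L=\tilde\vt^2+\Big(\frac23\frac{\vt J}{J}+\frac12\frac{\vt J}{J-1}-\frac{\vt^2J}{\vt J}\Big)\tilde\vt+\frac1{144}\frac{\vt J}{J}\frac{\vt J}{J-1},
\qquad \tilde\vt=\vt+\frac{\vt\Delta}{12\Delta}.
\end{equation}
Write $L=\vt^2+a_1\vt+a_0$. The coefficients are built from logarithmic derivatives of functions whose zeros and poles lie in $\Sigma\cup\{0,\infty\}$. Hence
\begin{equation}\label{eq:RL}
RL=\sum_{b=0}^m t^b c_b(\vt)
\end{equation}
with polynomials $c_b$ of degree at most $2$. The roots of $c_0$ and $c_m$ are the exponents at $0$ and $\infty$. They lie in $\frac1{12}\Z$ and are bounded in terms of $h$.

We also use the associated first order system. For a function $f$, put
\[
\vec f=\begin{pmatrix}0\\f\end{pmatrix},\qquad
\nabla=\vt-\begin{pmatrix}0&1\\-a_0&-a_1\end{pmatrix}.
\]
Then $\nabla Z=\vec f$ if and only if $Z=(z,\vt z)^T$ with $Lz=f$.

\subsection{The Manin map}
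Let $s=t^{1/n}$. For $P\in\Gamma_n$, let $z(P)=\int_O^P\omega$. By Manin \cite{Man}, the function $\mu(P)=Lz(P)$ lies in $\Kb(s)$, is given by an algebraic formula, and is additive in $P$. We extend $\mu$ linearly over any field of constants containing $\Kb$. Put
\[
\beta=\max(\tfrac14\deg A,\tfrac16\deg B),\qquad I=(-\beta,-\beta+\tfrac1{12})\subset\mathbb{R}.
\]

\begin{prop}\label{prop:manin}
The map $\mu$ is injective on $\Kb\otimes\Gamma_n$. For $P\in\Gamma_n$, the function $R\mu(P)$ is a Laurent polynomial in $s$, and $t^{-\theta}\mu(P)$ vanishes at $0$ and $\infty$ for every rational $\theta\in I$.
\end{prop}

\begin{proof}
We may work over $\CC$. The monodromy of $z(P)$ defines a class $\kappa(P)$ in the first cohomology of the period lattice. If $\kappa(P)=0$, then $z(P)$ has a single-valued branch, so $P$ is divisible in $\Gamma_n$ by every integer. Therefore $\kappa$ is injective on $\Q\otimes\Gamma_n$, and hence on $\CC\otimes\Gamma_n$. If $\mu(X)=0$, then $z(X)$ is a combination of periods. So $\kappa(X)=0$ and $X=0$.

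At a nonzero finite point, a multiple of $P$ passes through the smooth locus of the fibre and has a holomorphic logarithm. Thus $R\mu(P)$ is regular there.

Let $\alpha=\min(\frac14\operatorname{ord}_0A,\frac16\operatorname{ord}_0B)$. The curve with coefficients $t^{-4\alpha}A$, $t^{-6\alpha}B$ is semistable at $0$. So a multiple of $P$ has a logarithm of the form $t^{-\alpha}$ times a power series in a root of $t$, and $\mu(P)=O(t^{-\alpha})$ at $0$. In the same way $\mu(P)=O(t^{-\beta})$ at $\infty$. Finally $\alpha\le\beta$, and equality would make $J$ constant. Thus $I\subset(-\beta,-\alpha)$.
\end{proof}

\subsection{Fourier analysis on Kummer covers}
Call $n$ a \emph{jump} of $E$ if a faithful character of $\Gal(\Kb(s)/\Kb(t))$ occurs in $\Kb\otimes\Gamma_n$. For any exponent $\theta$, let $\cF(\theta)$ be the vector space with basis
\[
t^{\theta+l}/R,\qquad 1\le l\le m-1 .
\]
We let an automorphism $\sigma$ of the constants act on $X=\sum x_k\otimes P_k$ through the coefficients only, so that $\sigma X=\sum\sigma(x_k)\otimes P_k$. Let $\zeta_n$ be a primitive $n$-th root of unity.

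\begin{prop}\label{prop:fourier}
Let $n$ be a jump, and let $\theta\in\Q$ have exact denominator $n$. There is an $X\in\Q(\zeta_n)\otimes\Gamma_n$ such that, whenever $\sigma(\zeta_n)=\zeta_n^b$ and $\theta'\in I\cap(b\theta+\Z)$, the function $\mu(\sigma X)$ is a nonzero element of $\cF(\theta')$.
\end{prop}

\begin{proof}
The representation $\Q\otimes\Gamma_n$ is rational, so every faithful character occurs. Let $X$ be a nonzero eigenvector transforming like $t^\theta$. Then $\sigma X$ transforms like $t^{b\theta}$, and Proposition \ref{prop:manin} applies.
\end{proof}

From now on $p\ge5$ is a fixed prime, and analytic functions have coefficients in $\CC_p$, with $|p|=1/p$. We bound the $p$-part and the prime-to-$p$ part of a jump separately.

\begin{thm}\label{thm:wild}
There is a $k_0=k_0(h,p)$ such that no curve over $\Qpb(t)$ of height at most $h$ has a jump divisible by $p^{k_0}$.
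\end{thm}

\begin{thm}\label{thm:tame}
Let $K/\Q_p$ be finite. The jumps prime to $p$ of the curves over $K(t)$ of height at most $h$ are bounded in terms of $h$ and $K$.
\end{thm}

These imply Theorem \ref{thm:main}. Indeed, all number fields of degree at most $D$ embed in one finite extension of $\Q_5$, so we may take $K$ to be $p$-adic. Let $n=p^kn'$ be a jump, with $p\nmid n'$. Then $k<k_0$. Moreover, $n'$ is a jump of the pullback of $E$ by $t\mapsto t^{p^k}$, which has height at most $p^{k_0}h$. So $n$ is bounded. The elementary passage from jumps to points is given in Appendix \ref{app}.

\section{Standard lemmas about discs and annuli}\label{sec:local}

A nowhere vanishing function on an open annulus with coordinate $w$ has the form $cw^k(1+f)$ with $|f|<1$. On an open disc the same holds with $k=0$. We count punctured open discs as annuli. It follows that if $J$ omits $0,1,\infty$ on an open disc or annulus, then its image lies in a single residue disc of $\PP^1$.

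\begin{lem}\label{lem:frame}
Let $\cA$ be an open annulus in the $t$-line, disjoint from $\Sigma\cup\{0\}$, with coordinate $w=t-t_0$. Then $\nabla$ has a fundamental matrix $Uw^{\mathsf N}$ on $\cA$, where $U\in\GL_2(\cO(\cA))$ and $\mathsf N$ is a rational matrix with eigenvalues in $\frac1{12}\Z\cap[0,1)$. If $\cA$ is a punctured disc, then $U$ is meromorphic at the puncture.
\end{lem}

\begin{proof}
The local solutions of our hypergeometric equation converge on each residue disc of the $J$-line. At $0,1,\infty$ this is because the parameters are rational and $p$-integral. Elsewhere it is the convergence of the Gauss--Manin connection in good reduction \cite{Dw69}. Substitute $J$ into these solutions and multiply by $\Delta^{-1/12}$. The twelfth root and the logarithm of $1+f$ are analytic when $|f|<1$, so the result has the stated form. The Wronskian is a constant times $t(2AB'-3A'B)/\Delta$, so $U$ is invertible.
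\end{proof}

This lemma lets us integrate on $\cA$. For $\eta\in\cO(\cA)^2$, write $(w/t)U^{-1}\eta=\sum\eta_kw^k$. Fix a matrix $\mathsf N^+$ with $\mathsf N\mathsf N^+\mathsf N=\mathsf N$, and set
\begin{equation}\label{eq:S}
\res\eta=\eta_0\bmod\operatorname{im}\mathsf N,\qquad
S\eta=U\Big(\sum_{k\ne0}(k-\mathsf N)^{-1}\eta_kw^k-\mathsf N^+\eta_0\Big).
\end{equation}
The equation $\nabla Z=\eta$ is solvable on a subannulus if and only if $\res\eta=0$. In that case its solutions are $S\eta+U\ker\mathsf N$, and they all extend to $\cA$.

Now suppose that $w=t$, and let $\theta$ belong to
\[
\Theta=(\Q\cap\Z_p)\setminus\tfrac1{12}\Z .
\]
Then $\nabla$ is bijective on $t^\theta\cO(\cA)^2$, and it is injective on every circle in $\cA$. Its inverse is
\begin{equation}\label{eq:Stheta}
S_\theta\colon\ U\sum\eta_kt^{\theta+k}\longmapsto U\sum(\theta+k-\mathsf N)^{-1}\eta_kt^{\theta+k}.
\end{equation}
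The series converge because the inverse matrices grow at most polynomially in $k$.

We turn to sections. A point of a smooth fibre is \emph{formal} if it is $O$ or satisfies $|x|>\max(|A|^{1/2},|B|^{1/3})$. Such points form the kernel of reduction. For a section, being formal is an open condition on the Berkovich line.

\begin{lem}\label{lem:rank}
Let $D$ be an open disc in the $s$-line, not containing $0$, in which $AB\Delta$ has $e$ distinct zeros. Let $\Gamma_D\subset\Gamma_n$ consist of the sections of which some positive multiple is formal on $D$ away from these zeros. Then:
\begin{enumerate}
\item for $P\in\Gamma_D$, the $p$-adic logarithm $z(P)$ is analytic on $D$;
\item the group $\Gamma_n/\Gamma_D$ is free, of rank bounded in terms of $e$, and it is zero if $e=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $P$ is formal. Its parameter $w=x/y$ satisfies $|Aw^4|<1$ and $|Bw^6|<1$. By minimality of the equation, $w$ has no pole in $D$. By the maximum principle, the series for the formal logarithm converges on each closed subdisc.

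(2) The quotient is torsion-free by definition. Remove from $D$ the $e$ zeros and the branch points of the tree joining them to the boundary of $D$. There are at most $e$ branch points. What remains is a union of at most $2e$ open annuli and of open discs.

Consider one of these discs or annuli. After adjoining a twelfth root of the coordinate on an annulus, there are two cases.

If $|J|\le1$, then $E$ has good reduction there, equal to a constant curve over $\overline{\mathbb F}_p$. The residue fields of the points of the disc or annulus are $\overline{\mathbb F}_p$ or rational over it, so a section reduces to a constant point at each of them. By connectedness this point is the same everywhere. It is torsion, so a multiple of the section is formal.

If $|J|>1$, then $E$ is a Tate curve with parameter $\mathfrak q$. Discs and annuli are simply connected, so a section lifts to a unit $u=cw^k(1+f)$. Record the pair $(v_p(c),k)\in\Q^2$, modulo the line spanned by the corresponding pair for $\mathfrak q$. If this invariant vanishes, as it always does on a disc, then a multiple of the section is formal.

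In both cases, a section which is formal at one point of a disc is formal on all of it.

Now consider a branch point. If $E$ has good reduction there, then sections reduce to points of an elliptic curve over $\overline{\mathbb F}_p(w)$ with at most $e+1$ bad places. These have rank at most $2(e+1)$ by the Ogg--Shafarevich bound; see \cite{Ul11}. If the reduction is multiplicative, then a multiple of any section has Tate coordinate $u$ with $|u|=1$, defined over an extension of degree at most $2$. By the discussion of discs, the reduction of $u$ can have zeros and poles only above the at most $e+1$ directions of the tree. So these reductions also have rank at most $2(e+1)$.

We have defined a linear map from $\Q\otimes\Gamma_n$ to a space whose dimension is bounded in terms of $e$. A section in its kernel has a multiple which is formal at all branch points and on all the annuli. By openness it is then formal on the remaining discs too.
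\end{proof}

\section{Proof of the bound on the \texorpdfstring{$p$}{p}-part}\label{sec:wild}

In this section we prove Theorem \ref{thm:wild}. Let $n$ be a jump with $k=v_p(n)$ large. Let $M$ be a power of $p$, to be chosen in terms of $h$ and $p$, and put $\tau=t^{1/M}=s^{n/M}$. Choose $\sigma\in\Gal(\Qpb/\Q_p)$ with $\sigma(\zeta_n)=\zeta_n^{1-n/M}$. We will use an exponent of the form
\begin{equation}\label{eq:theta0}
\theta_0=\frac1n+\frac{iM}{p^k}+\frac{i'}M,\qquad i,i'\in\Z,
\end{equation}
where $i'$ is chosen so that $\theta_0$ lies in $I$, within $1/M$ of its right endpoint. It has exact denominator $n$. Proposition \ref{prop:fourier} gives an $X$ with $\sigma^MX=X$ and
\begin{equation}\label{eq:wildX}
0\ne\mu(\sigma^aX)\in\cF(\theta_0-a/M)\qquad(0\le a\le M/12-2).
\end{equation}

\subsection{A residue relation}
Cover $\Sigma$ by disjoint open discs $D=\{|t/\xi_D-1|<p^{1-k}\}$, with $\xi_D\in\Sigma$. Choose $p^{-k}<r<p^{1-k}$ so that the smaller discs $|t/\xi_D-1|<r$ still cover $\Sigma$. Let $\Omega\subset\PP^1$ be the complement of the smaller discs.

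On $\cO(\Omega)$ the operator $\vt$ has norm at most $1/r$, and \eqref{eq:L} gives $\|a_1\|\le r^{-1}$ and $\|a_0\|\le r^{-2}$. So for $|\theta|=p^k$ the operator
\[
t^{-\theta}Lt^\theta=\theta^2+\theta(2\vt+a_1)+L
\]
is inverted by a Neumann series. The inverse preserves vanishing at $0$ and $\infty$. The same series works on each annulus $\cA_D=\{r<|t/\xi_D-1|<p^{1-k}\}$.

Fix a component $\tilde D$ of the preimage of $D$ in the $s$-line. It is an open disc, and a cyclic cover of $D$ of degree $p^2$. The function $\tau$ descends from $\tilde D$ to $D$. For $P\in\Gamma_n$, take the part of $\mu(P)|_{\tilde D}$ which transforms like $t^{\theta_0}$ under the group of this cover. On $\cA_D$ it equals $L(t^{\theta_0}f_P)$ for a unique $f_P\in\cO(\cA_D)$. Define
\[
\lambda_{D,P}(\phi)=\Res_{\cA_D}\Big(\phi f_P\frac{dt}t\Big),\qquad \phi\in\cO(D).
\]
If $P\in\Gamma_{\tilde D}$, then $f_P$ is analytic on $D$ by Lemma \ref{lem:rank}(1), so $\lambda_{D,P}=0$.

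Choose a basis of each $\Gamma_n/\Gamma_{\tilde D}$, and let $\lambda_1,\dots,\lambda_d$ be the resulting functionals for all the discs together. By Lemma \ref{lem:rank}(2), after padding with zeros, $d$ depends only on $h$ and $p$. Let $v\in\CC_p^d$ be the vector of coordinates of $X$. Then $\sigma^aX$ has coordinates $\sigma^av$. Put
\[
e(a)=(\lambda_1(\tau^a),\dots,\lambda_d(\tau^a)).
\]
For $a$ as in \eqref{eq:wildX}, write $\mu(\sigma^aX)=L(t^{\theta_0}\tau^{-a}f)$ with $f\in\cO(\Omega)$ and $f(0)=f(\infty)=0$. The residue theorem for $f\,dt/t$ gives
\begin{equation}\label{eq:wildrel}
e(a)\cdot\sigma^av=0\qquad(0\le a\le M/12-2).
\end{equation}

\subsection{Propagating the relation}
The next lemma lets us extend \eqref{eq:wildrel} to all large $a$.

\begin{lem}\label{lem:zeros}
Let $N_0=(32h)^d(64h)^d$. For fixed $M$ and sufficiently large $k$, the exponent \eqref{eq:theta0} can be chosen so that the following holds. Each minor of the matrix with rows
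\[
\sigma^{-j}e(a+j),\qquad 0\le j\le(d+2)N_0,
\]
viewed as a function of $a\ge0$, either vanishes identically or has no $N_0$ consecutive zeros. The required size of $k$ depends only on $h$, $p$ and $M$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:wild} assuming Lemma \ref{lem:zeros}]
Take $M\ge12((d+2)N_0+2)$. Put $u(a)=\sigma^{-a}e(a)$. Let $V_l(a)$ be the span of $u(a),\dots,u(a+l)$, and let $d_l=\max_a\dim V_l(a)$. Since $d_l\le d$, there is an $l$ between $N_0$ and $(d+1)N_0$ with $d_l=d_{l+N_0}$.

By the lemma, the set $Y=\{a:\dim V_l(a)=d_l\}$ meets every block of $N_0$ consecutive nonnegative integers. If $a<a'\le a+N_0$ lie in $Y$, then $V_l(a)$ and $V_l(a')$ both equal $V_{l+N_0}(a)$. So $V_l(a)$ is a single space $V$ for $a\in Y$, and $V$ contains $u(a)$ for all $a\ge N_0$.

Apply \eqref{eq:wildrel} to the window beginning at the least element of $Y$. It shows that $V$ annihilates $v$. Taking $a=Mj$, we obtain
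\[
\sum_D\lambda_{D,X}(t^j)=0\qquad(j\ge1).
\]
By Runge approximation, each $\lambda_{D,X}$ is zero. So the function $f$ with $\mu(X)=L(t^{\theta_0}f)$ extends to $\PP^1$. It vanishes at $0$, and hence $\mu(X)=0$. This contradicts \eqref{eq:wildX}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zeros}]
The function $t^{-\theta_0}RL(t^{\theta_0}f_P)$ is analytic on $D$. Integrating by parts in \eqref{eq:RL} shows that each $\lambda_i$ satisfies
\[
\sum_{b=0}^mc_b(\theta_0-a/M-b)\,\lambda_i(\tau^{a+Mb})=0 .
\]
Fix a set of at most $d$ rows, and let $G(a)$ be a minor using these rows. It is a sum of products of solutions of the corresponding shifted and conjugated recurrences. Linear algebra over $\CC_p(\theta)$ therefore gives a nonzero recurrence
\begin{equation}\label{eq:prodrec}
\sum_{b=0}^{m^d}C_b(\theta_0-a/M)\,G(a+Mb)=0 .
\end{equation}
The polynomials $C_b$ have degree bounded in terms of $d$ and $m$, and they do not depend on $\theta_0$.

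For large $k$, each $\lambda_i$ is a bounded functional on a closed disc $|\tau/\tau_D-1|\le1/p$. Such discs are cosets of a multiplicative group. By convolution,
\[
G(a)=\sum_\gamma\Lambda_\gamma(\tau^a),
\]
where $\Lambda_\gamma$ is a bounded functional on $\cO(D_\gamma)$, and the $D_\gamma=\{|\tau/\tau_\gamma-1|\le1/p\}$ are at most $(32h)^d$ disjoint discs. These discs do not depend on $\theta_0$ either. By \eqref{eq:prodrec} and Runge approximation, each $\Lambda_\gamma$ kills the image of
\[
\mathcal P=\sum_b\tau^{Mb}\,C_b\Big(\theta_0-\frac{\tau}{M}\frac d{d\tau}\Big).
\]

We now choose $\theta_0$ so that $\mathcal P$ is close to a multiplication operator. View $P(\theta)=\sum_b\tau^{Mb}C_b(\theta)$ as a polynomial with coefficients in $\cO(D_\gamma)$, and let $\|P\|$ be its Gauss norm on $|\theta|\le p^k$. As $i$ runs over a bounded range, the points \eqref{eq:theta0} have mutual distances at least $cp^k$. Here and below, the constants are positive and depend only on $h$, $p$ and $M$. By Lagrange interpolation, all but $\deg P$ of these points satisfy $\|P(\theta_0)\|\ge c'\|P\|$. There are boundedly many sets of rows and boundedly many discs, so one $\theta_0$ works for all of them. Taylor expansion at $\theta_0$ then gives
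\[
\|\mathcal P-P(\theta_0)\|\le\epsilon\|P(\theta_0)\|,\qquad \epsilon=c''p^{-k}.
\]

The map $\tau\mapsto\tau^M$ is injective on $D_\gamma$, so $P(\theta_0)$ has $n_\gamma\le m^d$ zeros there. By Weierstrass division, $\Lambda_\gamma$ attains its norm on one of the functions
\[
\big((\tau/\tau_\gamma-1)/p\big)^j,\qquad 0\le j<n_\gamma ,
\]
and it is zero if $n_\gamma=0$. Moreover, $\Lambda_\gamma(\tau^a)$ differs by at most $\epsilon|\tau_\gamma|^a\|\Lambda_\gamma\|$ from the value of $\Lambda_\gamma$ on the remainder of $\tau^a$ modulo $P(\theta_0)$.

Let $n_0=\sum n_\gamma\le N_0$, and suppose that $G(a)=0$ for $a_0\le a<a_0+n_0$. This is a square linear system for the values of the $\Lambda_\gamma$ on the functions above. Its matrix is the matrix of remainders, with each entry changed by at most $\epsilon|\tau_\gamma|^a$.

List the numbers $|\tau_\gamma|$, with multiplicities $n_\gamma$, as $x_1\le\dots\le x_{n_0}$. Put $x=\prod x_j^{a_0+j-1}$. Every term in the expansion of the determinant has size at most $x$, and the perturbation changes the determinant by at most $\epsilon x$. The unperturbed determinant is a confluent Vandermonde determinant, of size
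\[
\prod_\gamma|\tau_\gamma|^{a_0n_\gamma}\,|p\tau_\gamma|^{n_\gamma(n_\gamma-1)/2}\prod_{\gamma<\gamma'}|\tau_\gamma-\tau_{\gamma'}|^{n_\gamma n_{\gamma'}}\ \ge\ p^{-n_0^2}x .
\]
So if $\epsilon<p^{-N_0^2}$, all the $\Lambda_\gamma$ vanish, and $G$ is identically zero.
\end{proof}

\section{The construction of Frobenius chains}\label{sec:chains}

We turn to Theorem \ref{thm:tame}. In this section we attach to $E$, and to an integer $n$ prime to $p$, a system of linear equations in finitely many unknowns. We analyse it in Section \ref{sec:tame}.

\subsection{Normalizations}
The field $K$ has finitely many extensions of each degree. So we may enlarge it, independently of $E$, to contain $\Sigma$. We then adjoin a twelfth root of a uniformizer. Let $\pi$ be a uniformizer of the resulting field, still called $K$, and fix compatible powers $\pi^\rho$ for $\rho\in\Q$. Let $q>800h$ be a power of the order of the residue field. Choose $\sigma\in\Gal(\Kb/K)$ which fixes every $\pi^\rho$ and induces $x\mapsto x^q$ on the residue field.

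The set $\Sigma$ lies on at most $32h$ circles $T=\{|t|=|\pi|^{\nu_T}\}$. When working near $T$, we use the coordinates $\pi^{-\nu_T}t$ and $\pi^{-\nu_T/n}s$, and we call them $t$ and $s$ again.

A residue disc $D\subset T$ is \emph{bad} if it meets $\Sigma$. Let $t_D\in K$ be its Teichm\"uller centre. Let $W$ be the complement in $T$ of the bad discs, and put
\[
W_\epsilon=\{p^{-\epsilon}\le|t|\le p^\epsilon,\ \ |t-t_D|\ge p^{-\epsilon}\text{ for all bad }D\subset T\}.
\]
Since $\Sigma\subset K$, the following annuli contain no point of $\Sigma$:
\begin{equation}\label{eq:ends}
\cA_D=\{|\pi|<|t-t_D|<1\},\qquad \{|\pi|<|t|<1\},\qquad\{1<|t|<|\pi|^{-1}\}.
\end{equation}
We fix a small rational $\epsilon>0$, depending only on $K$, $h$ and $q$.

\subsection{The Frobenius equation of a section}
For $P\in\Gamma_n$, let $z(P)$ now be the fibrewise $p$-adic logarithm, and put $Z_P=(z(P),\vt z(P))^T$. Near each smooth fibre a multiple of $P$ is formal. So $Z_P$ is locally analytic, and $\nabla Z_P=\vec\mu(P)$. The next lemma says that its failure to be fixed by Frobenius is rigid analytic. It is closely related to Buium's differential characters \cite{Bui}.

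\begin{lem}\label{lem:frob}
For each $T$ there is an $F\in\GL_2(\cO(W_{2\epsilon}))$ such that the semilinear operator
\[
(\Phi Z)(s)=F(t)\,Z^\sigma(s^q)
\]
satisfies $\nabla\Phi=q\Phi\nabla$ and has the following property. For each $P\in\Gamma_n$, the function $\Phi Z_P-Z_P$ on the preimage of $W$ extends to an analytic function $g_P$ on a strict neighbourhood. If $\tilde D$ is a residue disc of the $s$-line and $P\in\Gamma_{\tilde D}$, then $g_P=\Phi Z_P-Z_P$ near the boundary of $\tilde D$ as well.
\end{lem}

\begin{proof}
Here $Z_P^\sigma$ means $Z_{P^\sigma}$, where $P^\sigma$ is the section with conjugated coefficients. Rescale the equation of $E$ over $K$ so that $\max(|A|,|B|)=1$ at the Gauss point of $T$.

We may replace $P$ by a multiple. We may also remove finitely many further residue discs from the preimage of $W$. Indeed, $P\in\Gamma_{\tilde D}$ for such a disc by Lemma \ref{lem:rank}, so the last assertion extends $g_P$ across it.

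\emph{Good reduction.} Suppose that $|\Delta|=1$ at the Gauss point. Let $\varphi$ be the overconvergent lift of Frobenius on the locus $y\ne0$ given by $t\mapsto t^q$ and $x\mapsto x^q$. With $\boldsymbol\omega=(\omega,x\omega)^T$, we have an identity of relative forms
\[
\varphi^*\boldsymbol\omega=G\boldsymbol\omega+d\mathbf f ,
\]
where $\mathbf f$ is overconvergent and odd in $y$; see \cite{Ked}, and \cite{Hub} for families. The matrix $G$ is invertible and horizontal for the Gauss--Manin connection. It is a universal overconvergent function of $A$, $B$, $\Delta^{-1}$, $(A(t^q)-A^q)/\pi$ and $(B(t^q)-B^q)/\pi$. In particular it is defined on $W_{2\epsilon}$.

Let $\mathbf I(P)=\frac12\int_{-P}^P\boldsymbol\omega$ be the Coleman integral \cite{Col}. The Gauss--Manin formula reads
\[
Z_P=H\,\mathbf I(P)+r_P .
\]
Here $H$ is a matrix of rational functions of $t$, invertible off $\Sigma\cup\{0,\infty\}$, and $r_P$ is rational in $s$. For formal sections this is an identity of power series, and the addition law extends it to all sections. Put $F=H(t)G^{-1}H(t^q)^{-1}$.

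If $P$ reduces to a $2$-torsion point at the Gauss point, then $2P$ is formal on a strict neighbourhood of the complement of finitely many residue discs. Both assertions are then clear. Otherwise, after removing finitely many residue discs, $x(P)$ is integral and $y(P)$ is a unit. The change of variables formula gives
\begin{equation}\label{eq:coleman}
\mathbf I(P^\sigma(s^q))-G\,\mathbf I(P(s))=\mathbf f(P(s))+\int_{\varphi(P(s))}^{P^\sigma(s^q)}\boldsymbol\omega .
\end{equation}
The two endpoints are congruent, so the last integral is a convergent power series in the difference of their $x$-coordinates. Thus the right side is overconvergent, and this defines $g_P$.

Suppose now that $P$ is formal on $\tilde D$, and let $s\in\tilde D$ be close to the boundary. On formal points, $\mathbf I$ is the odd Laurent primitive of $\boldsymbol\omega$ in the parameter $x/y$. The point $P^\sigma(s^q)$ is formal, and hence so is the nearby point $\varphi(P(s))$. Therefore $\mathbf I\circ\varphi-G\mathbf I-\mathbf f$ is defined on the circle $|x|=|x(P(s))|$ of the fibre. It is odd and has zero differential, so it vanishes. Hence \eqref{eq:coleman} holds at $s$ too.

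\emph{Multiplicative reduction.} Suppose that $|\Delta|<1$ at the Gauss point. Then $E$ is a Tate curve over a double cover of $W_{2\epsilon}$. Its parameter $\mathfrak q$ is analytic on $W_{2\epsilon}$, and $\omega=\varpi\,du/u$, where $\varpi^2$ is a unit of absolute value $1$ on $W$. Lift $t\mapsto t^q$ to the double cover by requiring $\varpi(t^q)\equiv\varpi^q$. Let $\mathfrak q_1$ be a $K$-multiple of $\mathfrak q$ of Gauss norm $1$, and put $\psi=\log(\mathfrak q_1(t^q)/\mathfrak q_1^q)$.

Replace $(z,\vt z)$ by the coordinates
\[
Y_1=z/\varpi,\qquad Y_2=\vt Y_1\big/(\vt\mathfrak q/\mathfrak q).
\]
This is allowed because $\vt\mathfrak q$ vanishes only where $\vt J$ does. In these coordinates the solutions of $\nabla$ are $(1,0)$ and $(\log\mathfrak q_1,1)$. So
\[
\Phi Y=\begin{pmatrix}q&\psi\\0&1\end{pmatrix}^{-1}Y^\sigma(s^q)
\]
is horizontal. It does not depend on the sign of $\varpi$, and so it defines $F$.

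A multiple of $P$ has a Tate coordinate $u$ with $|u|=1$ at the Gauss point. After removing finitely many residue discs, $u$ is an overconvergent unit, and $Y_1=\log u$. Then $Y_2$ and
\[
Y_1^\sigma(s^q)-qY_1=\log\big(u^\sigma(s^q)/u^q\big)
\]
are overconvergent. If $P$ is formal on $\tilde D$, then $|u-1|<1$ near the boundary of $\tilde D$, and the same identity holds there.
\end{proof}

By construction, $P\mapsto g_P$ is additive and commutes with the group of the cover $s\mapsto t$. Also
\begin{equation}\label{eq:nablag}
\nabla g_P=q\Phi\vec\mu(P)-\vec\mu(P).
\end{equation}
The neighbourhood in the lemma depends on $P$. However, by the remarks after Lemma \ref{lem:frame}, equation \eqref{eq:nablag} extends $g_P$ along the annuli \eqref{eq:ends}. So $g_P$ is analytic over all of $W_\epsilon$.

\subsection{The local data}
Let $D$ be a bad disc. Identify it with one of the residue discs $\tilde D$ above it. Let $S_D$ and $\res_D$ be the operators \eqref{eq:S} on $\cA_D$, and let $H_D=U\ker\mathsf N$ be the space of horizontal sections there. Fix a point $b_D$ with $|b_D-t_D|=p^{-\epsilon}$.

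Let $f\in R^{-1}\cO(D)$ and $c\in H_D$. Let $z$ be the first entry of $S_D\vec f+c$, and define
\[
\operatorname{ob}_D(f,c)=\Big(\res_D\vec f,\ \big(\Res_{\cA_D}t^lz\,dt/t\big)_{0\le l<l_0}\Big).
\]
If $l_0$ is large in terms of $h$, then
\begin{equation}\label{eq:ob}
\operatorname{ob}_D(f,c)=0\iff S_D\vec f+c\text{ solves }\nabla Z=\vec f\text{ and is analytic on }D .
\end{equation}
Indeed, if $\res_D\vec f=0$, then $RLz$ is analytic on $D$. By \eqref{eq:RL}, the moments $m_l=\Res t^lz\,dt/t$ satisfy $\sum_bc_b(-l-b)m_{l+b}=0$. The leading coefficient is nonzero once $l$ is large in terms of $h$. So all the moments vanish if the first $l_0$ do.

For $P\in\Gamma_{\tilde D}$ we have $Z_P=S_D\vec\mu(P)+c_D(P)$ with $c_D(P)\in H_D$. Extend $c_D$ to a homomorphism $\Gamma_n\to H_D$ in any way, and put $Z_D(P)=S_D\vec\mu(P)+c_D(P)$. By Lemmas \ref{lem:rank} and \ref{lem:frob}, the two homomorphisms on the left of \eqref{eq:localdata} below vanish on $\Gamma_{\tilde D}$. Hence there are a homomorphism $a_D\colon\Gamma_n\to\Z^d$, with $d$ depending only on $h$, and matrices $\Lambda_D$, $\delta_D$ over $\CC_p$ such that
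\begin{equation}\label{eq:localdata}
\begin{aligned}
\operatorname{ob}_D(\mu(P),c_D(P))&=\Lambda_Da_D(P),\\
\big(\Phi Z_D(P)-Z_D(P)-g_P\big)(b_D)&=\delta_Da_D(P).
\end{aligned}
\end{equation}
We will need to know nothing about the entries of $\Lambda_D$ and $\delta_D$.

\subsection{Chains}
Let $\theta\in\Theta$ and $\rho\in\Q$. For an actual character these two numbers are equal. We separate them because the dependence on $\theta$ will be $p$-adic, and the dependence on $\rho$ will be real.

We regard $t^{q^j\theta}$ as a formal symbol. On passing to the coordinate of a circle $T$, we multiply it by $\pi^{\nu_Tq^j\rho}$. On a bad disc $D\subset T$, we further replace the symbol $t^{q^j\theta}$ by the analytic function $(t/t_D)^{q^j\theta}$. The operator $\Phi$ takes $t^{q^j\theta}$ to $t^{q^{j+1}\theta}$.

A \emph{state at time $j$} consists of an element $f_j\in t^{q^j\theta}R^{-1}\CC_p[t^{\pm1}]$ and, for each bad disc $D$, vectors $a_{j,D}\in\CC_p^d$ and $c_{j,D}\in H_D$, subject to
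\begin{equation}\label{eq:C1}
\operatorname{ob}_D(f_j,c_{j,D})=\Lambda_Da_{j,D}.
\end{equation}
Write $Z_{j,D}=S_D\vec f_j+c_{j,D}$. A state at time $j+1$ \emph{follows} a state at time $j$ if $a_{j+1,D}=\sigma a_{j,D}$ for all $D$, and if for each $T$ there is a $g\in t^{q^{j+1}\theta}\cO(W_\epsilon)^2$ with
\begin{equation}\label{eq:C2}
\nabla g=q\Phi\vec f_j-\vec f_{j+1},\qquad
(\Phi Z_{j,D}-Z_{j+1,D}-g)(b_D)=\delta_Da_{j+1,D}\quad(D\subset T).
\end{equation}
Such a $g$ is unique, because $\nabla$ is injective on the circle $|t|=p^\epsilon$.

A \emph{word} of length $\ell$ is a sequence of integers $k_0=0,k_1,\dots,k_\ell$ for which the real intervals $I_j=q^{-j}(k_j+I)$ satisfy $I_0\supset I_1\supset\dots\supset I_\ell$. Since $q>800h$, every word can be prolonged by at least $m$ consecutive values of $k_{\ell+1}$.

A \emph{chain} for this word is a sequence of states at times $0,\dots,\ell$, each following the previous one, with
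\[
f_j\in\cF(q^j\theta-k_j).
\]
A state is \emph{null} if $f_j=0$, and a chain is null if all its states are. For a null chain each $g$ is zero. So the null chains do not depend on $\theta$ or $\rho$.

\subsection{The linear system}\label{sec:system}
The function $g$ can be eliminated. Let $\eta=q\Phi\vec f_j-\vec f_{j+1}$. On the circles $|t|=p^{\pm\epsilon}$, the function $g$ must be $S_{q^{j+1}\theta}\eta$. On the boundary circle in $D$, we need $\res_D\eta=0$, and $g$ must be $S_D\eta+c'_{j,D}$ with $c'_{j,D}\in H_D$. By the Mittag-Leffler decomposition, these boundary values come from a function on $W_\epsilon$ if and only if
\[
\sum_{\text{boundary circles}}\pm\Res\big(\phi\,t^{-q^{j+1}\theta}g\,dt\big)=0\qquad\text{for all }\phi\in\cO(W_\epsilon).
\]
Take as unknowns the vectors $a_{0,D}$, the images under $\sigma^{-j}$ of the coordinates of $f_j$ and $c_{j,D}$, and the images under $\sigma^{-j-1}$ of the coordinates of $c'_{j,D}$. After we apply a suitable power of $\sigma$ to each equation, the conditions become linear. So the chains form the kernel of a matrix $\mathbf M(\theta,\rho)$. It has infinitely many rows, but its number of columns is bounded in terms of $h$ and $\ell$.

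\section{Proof of the bound on the prime-to-\texorpdfstring{$p$}{p} part}\label{sec:tame}

We first deduce Theorem \ref{thm:tame} from three lemmas, whose proofs follow. Say that a sequence $\theta_i\in\Theta$ \emph{converges regularly} to $\theta\in\Theta$ if $|\theta_i-\theta|\to0$ and there is a $c>0$ with
\[
|\theta_i+y|\ge c\,(1+|y|_\infty)^{-4}\qquad\text{for all $i$ and all }y\in\tfrac1{12}\Z .
\]
Here $|\cdot|_\infty$ is the real absolute value.

\begin{lem}\label{lem:points}
Let $n>12$ be a jump prime to $p$. Given a word of length $\ell$, and $\theta\in I_\ell$ with exact denominator $n$, there is a non-null chain with parameters $(\theta,\rho)=(\theta,\theta)$.
\end{lem}

\begin{lem}\label{lem:word}
There is an $\ell=\ell(h)$ such that, for any $E$, $n$, $\theta$ and $\rho$, some word of length $\ell$ has only null chains.
\end{lem}

\begin{lem}\label{lem:analytic}
Let $(E_i,n_i)$ be a sequence with $E_i/K(t)$ of height at most $h$, normalized as in Section \ref{sec:chains}. Suppose that the interval $I$ and a word are fixed. After passing to a subsequence, there are a Tate algebra $\mathcal T=\CC_p\langle X_1,\dots,X_e\rangle$, points $x_i$ of the closed unit polydisc, and constants $c_i\ne0$ with the following property.

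Each entry of $\mathbf M_i(\theta,\rho)$ is a linear combination of $1$ and the numbers $\pi^{\nu_{T,i}q^j\rho}$, $0\le j\le\ell$, with coefficients of the form $c_i\,G(\theta)(x_i)$. Each map $G\colon\Theta\to\mathcal T$ is independent of $i$, and it takes regularly convergent sequences to sequences converging to the value at the limit.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:tame} assuming Lemmas \ref{lem:points} through \ref{lem:analytic}]
Suppose that $E_i$ has a jump $n_i$ prime to $p$, and that $n_i\to\infty$. Fix $\theta_*\in\Theta$, and apply Lemma \ref{lem:word} with $(\theta,\rho)=(\theta_*,0)$. There are finitely many possibilities for $I$, for the word, and for the rank $r$ of $\mathbf M_i(\theta_*,0)$. So we may assume that these are constant, and that Lemma \ref{lem:analytic} applies.

The kernel of $\mathbf M_i(\theta_*,0)$ consists of the null chains, which are chains for all values of the parameters. By Lemma \ref{lem:points}, every $r\times r$ minor of $\mathbf M_i(\theta,\theta)$ therefore vanishes whenever $\theta\in I_\ell$ has exact denominator $n_i$. We will contradict this.

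Index the $r\times r$ minors by $\iota$. They have the form
\begin{equation}\label{eq:minor}
c_i^r\sum_{\alpha=1}^{\alpha_0}\pi^{\gamma_{\alpha,i}\rho}\,G_{\iota,\alpha}(\theta)(x_i),
\end{equation}
where the $\gamma_{\alpha,i}$ are fixed integer combinations of the $\nu_{T,i}$. After passing to a subsequence and collecting terms, we may assume that for each $i$ the $\gamma_{\alpha,i}$ are distinct.

Let $\mathfrak a_\alpha\subset\mathcal T$ be the ideal generated by the $G_{\iota,\alpha}(\theta)$ for all $\iota$ and all $\theta\in\Theta$. The ring $\mathcal T$ is Noetherian and its ideals are closed \cite[\S5.2]{BGR}. So there is a finite set $\Pi$ of pairs $(\iota,\theta)$ which supplies generators for every $\mathfrak a_\alpha$. Put
\[
N_{\alpha,i}=\max_{(\iota,\theta)\in\Pi}|G_{\iota,\alpha}(\theta)(x_i)|.
\]
By the open mapping theorem, there is a constant $C$ such that
\begin{equation}\label{eq:bautin}
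|G(x_i)|\le C\|G\|\,N_{\alpha,i}\qquad\text{for all }G\in\mathfrak a_\alpha\text{ and all }i.
\end{equation}
For each $i$ some minor is nonzero at $(\theta_*,0)$. Hence some $N_{\alpha,i}$ is nonzero.

The functions $\rho\mapsto\log(|\pi|^{\gamma_{\alpha,i}\rho}N_{\alpha,i})$, for $N_{\alpha,i}\neq0$, are affine with distinct slopes. So one of them is strictly the largest on an open interval $I'_i\subset I_\ell$ of length $|I_\ell|/\alpha_0$. Passing to a subsequence, we may assume that its index $\alpha$ is constant, and that $N_{\alpha,i}$ is attained at a fixed pair $(\iota,\theta)\in\Pi$.

Let $p^{e_i}$ be the least power of $p$ exceeding $n_i^{1/3}$. By inclusion and exclusion, the number of fractions in $I'_i$ which have exact denominator $n_i$ and are congruent to $\theta$ modulo $p^{e_i}$ is at least
\[
|I'_i|\,\#(\Z/n_i)^\times\,p^{-e_i}-\#\{\text{divisors of }n_i\}.
\]
This is positive for large $i$. Let $\theta_i$ be such a fraction.

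We claim that $\theta_i$ converges regularly to $\theta$. Let $y\in\frac1{12}\Z$. Estimating the numerators gives
\[
|\theta+y|\gg(1+|y|_\infty)^{-1},\qquad|\theta_i+y|\gg n_i^{-1}(1+|y|_\infty)^{-1}.
\]
If $|\theta+y|>|\theta_i-\theta|$, then $|\theta_i+y|=|\theta+y|$. Otherwise $n_i\ll(1+|y|_\infty)^3$. The claim follows in both cases.

So $G_{\iota,\alpha'}(\theta_i)-G_{\iota,\alpha'}(\theta)$ tends to zero in $\mathfrak a_{\alpha'}$, for every $\alpha'$. By \eqref{eq:bautin}, for large $i$ we have
\[
|G_{\iota,\alpha'}(\theta_i)(x_i)|\le N_{\alpha',i}\quad\text{for all }\alpha',\qquad
|G_{\iota,\alpha}(\theta_i)(x_i)|=N_{\alpha,i}.
\]
Since $\theta_i\in I'_i$, the term of index $\alpha$ in \eqref{eq:minor} is strictly the largest at $(\theta_i,\theta_i)$. So the minor $\iota$ of $\mathbf M_i(\theta_i,\theta_i)$ is nonzero, which is the desired contradiction.
\end{proof}

It remains to prove the three lemmas.

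\begin{proof}[Proof of Lemma \ref{lem:points}]
Take $X$ from Proposition \ref{prop:fourier}, and put $X_j=\sigma^jX$. Extend $a_D$, $c_D$ and $P\mapsto g_P$ linearly. Since $q^j\theta-k_j\in I$, the function $f_j=\mu(X_j)$ is a nonzero element of $\cF(q^j\theta-k_j)$.

The map $a_D$ takes integer values on $\Gamma_n$, so $a_D(X_{j+1})=\sigma a_D(X_j)$. The operator $\Phi$ is $\sigma$-semilinear. So \eqref{eq:nablag} and \eqref{eq:localdata} give \eqref{eq:C1} and \eqref{eq:C2}, with $g=g_{X_{j+1}}$.

One normalization has to be adjusted. On $\tilde D$, the actual function $t^{q^j\theta}$ equals $\sigma^j(\zeta)(t/t_D)^{q^j\theta}$, for a root of unity $\zeta$ of order prime to $p$. We therefore take $a_{j,D}$ and $c_{j,D}$ to be $a_D(X_j)$ and $c_D(X_j)$ divided by $\sigma^j(\zeta)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:word}]
The argument has four steps.

\emph{Step 1. Let $\theta'\in\Theta$ and $f\in\cF(\theta')+\cF(\theta'+1)$. Suppose that $Lz=f$ has a solution in $t^{\theta'}\cO$ on an annular neighbourhood of each circle $T$. Then $f=0$.}

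By \eqref{eq:Stheta}, the equation has a unique solution on each annulus between consecutive circles, and on the punctured discs at $0$ and $\infty$. At the punctures these solutions are meromorphic. By uniqueness all the solutions glue, so $t^{-\theta'}z$ is a Laurent polynomial.

The exponents of $L$ at $0$ and $\infty$ are not in $\theta'+\Z$. So $z$ has the same orders as $f$ at these two points. Thus $t^{-\theta'}z$ vanishes at $0$ and is bounded at $\infty$, and it must be zero.

\emph{Step 2. Suppose that one state follows another, and that one of the two is zero. Suppose that the function $f$ of the other lies in a space $\cF(\theta')+\cF(\theta'+1)$. Then both states are zero.}

All the vectors $a_{j,D}$ and $a_{j+1,D}$ vanish. By \eqref{eq:ob} and \eqref{eq:C1}, the functions $Z_{j,D}$ and $Z_{j+1,D}$ are analytic on $D$, and they are primitives of $\vec f_j$ and $\vec f_{j+1}$. By \eqref{eq:C2}, the function $\Phi Z_{j,D}-Z_{j+1,D}-g$ is horizontal on the boundary circle in $D$ and vanishes at $b_D$. So it is zero on that circle.

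If the earlier state is zero, then $-g$ and the $Z_{j+1,D}$ glue to a primitive of $\vec f_{j+1}$ near $T$.

If the later state is zero, consider $t^{-q^{j+1}\theta}F^{-1}g$. It is the unique solution on $W_\epsilon$ of an equation pulled back by $t\mapsto t^q$. For small $\epsilon$, this map is a Galois cover $W_\epsilon\to W_{q\epsilon}$. So the solution descends, and $g=\Phi g_1$ for a primitive $g_1$ of $\vec f_j$ on $W_{q\epsilon}$. Then $g_1$ and the $Z_{j,D}$ glue.

In both cases Step 1 gives $f=0$. Then $g=0$, and so the vectors $c_{j,D}$ and $c_{j+1,D}$ vanish as well.

\emph{Step 3. Let $e=64h+32h(d+2)$, which bounds the dimension of the space of initial states of chains. A chain which is null at $e+1$ consecutive times is null.}

By Step 2, ``follows'' defines an injective semilinear map $\Psi$ from a subspace of the null states to the null states. It does not depend on the time. The domains of the powers $\Psi^j$ decrease, and they are constant for $j\ge e$. On the stable domain, $\Psi$ is a bijection.

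So the first of the $e+1$ given null states lies in a sequence of null states which is infinite in both directions. By Step 2, the chain agrees with this sequence.

\emph{Step 4. Choice of the word.}
Suppose that $k_0,\dots,k_j$ have been chosen, and let $V_j$ be the space of chains for this word. For any choice of $k_{j+1}$, the restriction map $V_{j+1}\to V_j$ is injective by Step 2. Consider $m$ consecutive allowed values of $k_{j+1}$. If one of them gives $\dim V_{j+1}<\dim V_j$, choose it.

Otherwise, every chain in $V_j$ extends for each of the $m$ values. By Step 2, the extensions for two adjacent values are equal. So $f_{j+1}$ lies in $\cF(\theta')\cap\cF(\theta'+m-1)$ for some $\theta'$, and this intersection is zero. Choose any of the values; then every chain is null at time $j+1$.

The dimension can drop at most $e$ times. So among $\ell=(e+1)^2$ steps, there are $e+1$ consecutive steps of the second kind. By Step 3, every chain of length $\ell$ is null.
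\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:analytic}]
Call a sequence $f_i$ in a Banach space \emph{analytic} if $f_i=c_if(x_i)$ for large $i$. Here the $c_i$ are scalars, the $x_i$ lie in a closed unit polydisc, and $f$ is a fixed power series, with coefficients in the Banach space, which converges on that polydisc.

Every sequence of scalars is analytic. Finitely many analytic sequences can be written with the same $c_i$ and $x_i$: use the largest of their scalar factors, and take the ratios as new variables. It follows that analytic sequences are stable under sums and bounded multilinear maps. They are also stable under powers of $\sigma$.

There are finitely many possibilities for the number of circles, the centres $t_D$, and the reduction type on each circle. The same is true of the slopes of $A$, $B$, $\Delta$ on the annuli \eqref{eq:ends}, and of the residue discs into which $J$ maps these annuli. Pass to a subsequence on which all these data are constant. The matrices $\mathsf N$ and the points $b_D$ can then be taken constant too.

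On each circle, divide each of $A$, $B$, $\Delta$, $2AB'-3A'B$ and $R$ by an element of $K$ so that it has Gauss norm $1$. Since the ring of integers of $K$ is compact, we may assume that these normalized polynomials converge. Their limits have Gauss norm $1$, and they have no zeros on $W_{2\epsilon}$ or on the annuli \eqref{eq:ends}. We may also assume that the constants which express $J$ and $J-1$ through the normalized polynomials converge in $\PP^1(K)$.

Fix closed subannuli of \eqref{eq:ends} large enough for all the evaluations in Section \ref{sec:system}. The proofs of Lemmas \ref{lem:frame} and \ref{lem:frob} obtain $U^{\pm1}$ and $F$ from the normalized polynomials by a fixed list of operations. These are ring operations, differentiation, inversion of units, multiplication by scalars, and substitution into fixed convergent series.

Because the valuation of $K$ is discrete, the quantities substituted remain in fixed closed subsets of the domains of convergence. So each operation is given by a convergent power series in a sufficiently small perturbation of the limiting coefficients. Therefore $U^{\pm1}$, $F$ and the functions $t^l/R$ form analytic sequences. So do $\Lambda_D$, $\delta_D$ and the integer powers of $\pi^{\nu_T}$ that occur, since they consist of boundedly many scalars.

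Apart from the factors $\pi^{\nu_Tq^j\rho}$, the entries of $\mathbf M_i$ arise from this finite list of sequences by bounded multilinear operations which do not depend on $i$. The parameter $\theta$ enters in only two ways. One is multiplication by $(t/t_D)^{\pm q^j\theta}$, which is continuous in $\theta\in\Z_p$. The other is the diagonal operator
\[
\sum\eta_kt^k\longmapsto\sum(q^j\theta+k-\mathsf N)^{-1}\eta_kt^k
\]
of \eqref{eq:Stheta}, which we apply from a closed annulus to a circle in its interior.

Along a regularly convergent sequence, each of these matrices converges, and their norms are bounded by a fixed polynomial in $|k|_\infty$. Restriction to the circle gains a factor which is exponentially small in $|k|_\infty$. So the diagonal operators converge in norm, and the lemma follows.
\end{proof}

\appendix

\section{From bounded jumps to a bounded level}\label{app}

We record the elementary step which completes the proof of Theorem \ref{thm:main}.

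\begin{lem}
There is an absolute constant $c$ such that, if every jump of $E$ divides $N_1$, then $\bigcup_n\Gamma_n=\Gamma_{cN_1}$.
\end{lem}

\begin{proof}
Let $\Gamma=\bigcup_n\Gamma_n$. The Galois group $\widehat\Z$ of the tower acts on $\Gamma$, and by hypothesis $N_1\widehat\Z$ acts trivially on $\Q\otimes\Gamma$.

A point of order $e$ in $\Gamma_n$ gives a non-constant map $\PP^1\to X_1(e)$, so $e\le12$. Hence $\Gamma_{\mathrm{tors}}$ is a subgroup of $(\Z/12!)^2$. There is therefore an absolute constant $c_1$ such that $G=c_1N_1\widehat\Z$ acts trivially on $\Gamma_{\mathrm{tors}}$. For $P\in\Gamma$, the map $\gamma\mapsto\gamma P-P$ is then a homomorphism $G\to\Gamma_{\mathrm{tors}}$, and it vanishes on $12!\,G$. So we can take $c=12!\,c_1$.
\end{proof}

\end{document}
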